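# The sharp regularity threshold for the random quadratic wave equation in every dimension $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quadratic wave equation on $\mathbb T^d$, $d\ge3$, with Gaussian initial data or additive Gaussian forcing for which the linear solution has regularity $s$. We prove that the renormalized smooth solutions converge almost surely, locally in time, when $-\min(1,d/4)<s\le0$. In three dimensions this covers the forcing $\langle\nabla\rangle^\beta\xi$ up to the variance blowup at $\beta=1/4$. For $d\ge4$ and $s\le-1$ we show that the third Picard term has a divergence that mass renormalization cannot remove. Thus for $d\ge5$ the Picard expansion breaks down strictly before the thresholds predicted by probabilistic scaling and by variance blowup.

## 1. Introduction

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $\omega_n=(1+|n|^2)^{1/2}$ and $\phi(n)=\omega_n^{-s-d/2}$. We study
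$$(\partial_t^2+1-\Delta)u=u^2+f$$
in two settings.

* **(D)** $f=0$ and $(u,\partial_tu)(0)=(\phi(\nabla)\xi_1,\langle\nabla\rangle\phi(\nabla)\xi_2)$, where $\xi_1,\xi_2$ are independent spatial white noises.
* **(F)** The data vanish and $f=\langle\nabla\rangle\phi(\nabla)\xi=\langle\nabla\rangle^\beta\xi$, where $\xi$ is space-time white noise and $\beta=1-s-d/2$.

In both cases the linear solution $\Psi$ belongs to $C_tH^{s'}$ exactly for $s'<s$. Fix a real radial $\rho\in C_c^\infty(\mathbb R^d)$ equal to $1$ near $0$. For dyadic $\Lambda$, replace $\phi$ by $\phi_\Lambda=\rho(\cdot/\Lambda)\phi$ and consider
$$u_\Lambda=\Psi_\Lambda+I(u_\Lambda^2-c_\Lambda),\qquad If(t)=\int_0^t\frac{\sin((t-t')\langle\nabla\rangle)}{\langle\nabla\rangle}f(t')\,dt'. \tag{1}$$
The second Picard term is $V_\Lambda=I(\Psi_\Lambda^2-\mathbb E\Psi_\Lambda^2)$.

### Known results

Oh and Okamoto [11] showed that $V_\Lambda$ diverges for $s\le-d/4$. The heuristics of Deng, Nahmod and Yue [4] give two critical exponents for $d\ge3$, namely $-3/2$ from probabilistic scaling and $-d/4$ from high-high-to-low interactions. They suggest the threshold $\max(-3/2,-d/4)$. The best positive results I know are the following.

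* For $d=2$, local well-posedness holds in the sharp range $s>-1/2$ (Deya [6], Oh–Okamoto [11]). The behaviour beyond this range is described in [8].
* For $d=3$, Gubinelli, Koch and Oh [7] treated $\beta=0$, that is, $s=-1/2$. Zhao [15] reached $\beta<1/8$, that is, $s>-5/8$, for a system with two distinct speeds and independent noises. His proof uses the gap between the speeds.
* For $d=4$, Deya [5] treated fractional noises corresponding to $s>-1/4$.
* For $d\ge5$, I know of no result with $s<0$.

### New results

**Theorem 1.** *Let $d\ge3$ and $-\min(1,d/4)<s\le0$, in setting (D) or (F). There are deterministic functions $c_\Lambda\in C([0,1])$ and an almost surely positive random time $\tau$ with the following property. Almost surely, the spatially smooth solutions $u_\Lambda$ of (1) all exist on $[0,\tau]$ and converge in $C([0,\tau];H^{s'})$ for every $s'<s$. The limit does not depend on $\rho$.*

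*If $s>-3/4$, and hence in the whole range when $d=3$, one may take the Wick constant $c_\Lambda=\mathbb E\Psi_\Lambda^2$.*

**Theorem 2.** *Let $d\ge4$ and $s\le-1$, in setting (D) or (F). For any real deterministic $m_\Lambda,c_\Lambda\in C([0,1])$ and any $\tau\in(0,1]$, the renormalized third Picard terms*
$$I(\Psi_\Lambda V_\Lambda-m_\Lambda\Psi_\Lambda-c_\Lambda)$$
*are not tight in $\mathcal D'((0,\tau)\times\mathbb T^d)$.*

Together with [11], Theorem 2 shows that the threshold in Theorem 1 is sharp for every $d\ge3$. The predicted threshold is therefore correct for $d=3,4$ and incorrect for $d\ge5$.

As in [11], sharpness means divergence of a Picard term; compare the notion of mild probabilistic ill-posedness in [12]. Nonlocal or multiplicative renormalizations are not excluded. Uniqueness in Theorem 1 means uniqueness of the limit of the smooth solutions.

### Method

We start from Zhao's treatment [15] of the operator $w\mapsto\Psi I(\Psi w)$. It is split into a deterministic contraction and a centered chaos, and the chaos is bounded through its four flattenings, a form of the random tensor estimate of [3]. We have no speed gap, so we control the contraction by a symmetrization of the kind used in [7, 2]. Three further steps give the sharp range.

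1. We retain the dispersive gain at every vertex and extend the splitting to third order. This factors the linearized operator into a frequency-raising and a frequency-lowering part, up to a smoothing error (Section 3).
2. We deduce the bounds on all stochastic sources from these operator bounds by the Gaussian Poincaré inequality, in the spirit of [9] (Section 4).
3. In high dimensions the remainder lies far below the deterministic well-posedness threshold. We therefore sum the whole Picard series. Each tree is cut into pieces of bounded size by a pigeonhole argument modelled on Baker's shifting technique [1] (Section 5).

## 2. Preliminaries

### Conventions

In Sections 2–5 fix $r$ with
$$\max(\tfrac12,-s)<r<\min(1,\tfrac d4),$$
taking $r<3/4$ if $s>-3/4$. Put $\kappa=1-r\in(0,\frac12)$. In these sections $\phi$ is any real, even, finitely supported symbol with
$$|\phi(n)|+\omega_n\max_{|e|=1}|\phi(n+e)-\phi(n)|\lesssim\omega_n^{r-d/2}. \tag{2}$$
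All estimates are uniform in such $\phi$.

Let $\Sigma=\{1,2\}$ in case (D) and $\Sigma=[0,1]$ in case (F). Regard $\xi$ as white noise over $\mathcal H=L^2(\mathbb T^d\times\Sigma)$. Extending $\Psi$ by zero outside $[0,1]$, we have
$$\widehat\Psi(t,n)=\phi(n)\int_\Sigma \mathbf 1_{[a(\varsigma),1]}(t)\sin(t\omega_n+\theta_n(\varsigma))\,\widehat\xi(n,d\varsigma), \tag{3}$$
with real phases $\theta_n$. Here $a=0$ in (D) and $a(\varsigma)=\varsigma$ in (F). For $t'\le t$ the covariance of the $n$-th mode is $\phi(n)^2C_n(t,t')$, where $C_n=\cos((t-t')\omega_n)$ in (D), and in (F)
$$C_n=\frac{t'}2\cos((t-t')\omega_n)+\frac{\sin((t-t')\omega_n)-\sin((t+t')\omega_n)}{4\omega_n}. \tag{4}$$

For a random element of a Banach space $E$, write $[G]_E=(\mathbb E\|G\|_E^2)^{1/2}$. Every random object to which we apply this notation is a polynomial in $\xi$ of bounded degree. We use two standard facts [10, 13].

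* **Hypercontractivity.** On Banach-valued Gaussian polynomials of bounded degree, all $L^p(\Omega)$ norms with $1\le p<\infty$ are equivalent. In particular, $[\,\cdot\,]$ is submultiplicative up to constants.
* **Poincaré inequality.** If $G$ is Hilbert-valued and $D$ is the Malliavin derivative, then $[G-\mathbb EG]\le[DG]_{\rm HS}$.

A random field $G$ is *covariant* if, for some $n\in\mathbb Z^d$, translating $\xi$ by $y$ turns $G(t,x)$ into $e^{-in\cdot y}G(t,x+y)$. It is *stationary* if $n=0$. For a covariant field, $\mathbb E|G(t,x)|^2$ is independent of $x$.

The letters $K,L,M,N,Q$ denote dyadic integers. A frequency $n$ has *size* $N$ if $N\le\omega_n<2N$, and $P_N$ projects onto these frequencies.

A small $\delta>0$ is fixed in Section 5. We write $a\lessapprox b$ if $a\le C_\delta N_*^{C\delta}b$, where $N_*$ is the largest dyadic parameter involved and $C$ depends only on $d,r$. Geometric sums with a fixed positive margin absorb these losses when $\delta$ is small.

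### Three elementary lemmas

**Lemma 1 (flattenings; cf. [3, 15]).** *Let $H_0,H_1$ be finite-dimensional Hilbert spaces. Let $X:H_0\to H_1$ be a $k$-fold Wiener integral with operator-valued kernel $h$. Suppose that, for every $S\subset\{1,\dots,k\}$, the flattening*
$$h:H_0\otimes\mathcal H^{\otimes S}\to H_1\otimes\mathcal H^{\otimes S^c}$$
*has norm at most $a$. Then $[X]_{\rm op}\lesssim_{k,\varepsilon}a(\dim H_0)^\varepsilon$ for every $\varepsilon>0$.*

*Proof.* Let $G$ be an $H_0$-valued multiple Wiener integral with kernel $g$. By the product formula, $XG$ is a finite sum of Wiener integrals whose kernels are flattenings of $h$ applied to $g$. Hence $[XG]\lesssim a[G]$ on polynomials of any fixed degree. The same holds for $X^*$. Summing over an orthonormal basis of $H_0$ gives, for every integer $p\ge1$,
$$\mathbb E\|X\|^{2p}\le\sum_e\mathbb E\langle e,(X^*X)^pe\rangle\lesssim_{k,p}a^{2p}\dim H_0.\qquad\square$$

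**Lemma 2 (counting; cf. [2, 4]).** *Fix $n_1$ of size $N_1$ and $j\in\mathbb R$. The number of $n_2$ of size $N_2$ with $|\omega_{n_2}\pm\omega_{n_1+n_2}-j|\lesssim1$ is*
$$\lesssim N_2^d/\min(N_1,N_2).$$
*For the plus sign and $N_1\le N_2$, it is $\lesssim N_2^{d-1}$.*

*Proof.* The case $n_1=0$ is clear. Otherwise, thicken the lattice points to unit cubes and use the coordinates $\varrho=|\eta|$, $\varrho'=|\eta+n_1|$. After integrating out the angles, the volume element is
$$c_d\,h^{d-3}\varrho\varrho'|n_1|^{-1}d\varrho\,d\varrho',$$
where $h\le\varrho$ is the distance to the axis $\mathbb Rn_1$. This density is $\lesssim N_2^{d-2}(N_1+N_2)/N_1$.

For fixed $\varrho\lesssim N_2$, the variable $\varrho'$ lies in an interval of length $O(1)$. This gives the first bound. For the plus sign, $|\varrho-\varrho'|\le|n_1|$ also confines $\varrho$ to an interval of length $O(N_1)$. $\square$

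**Lemma 3 (time integrals).** *Let $\Delta\subset[0,1]^k$, $k\le3$, be defined by boundedly many inequalities $t_v\le t_{v'}$, $t_v\le a$ or $t_v\ge a$, with $a\in[0,1]$. For any cube $\mathcal Q$ of side $N\ge2$,*
$$\sum_{j\in\mathbb Z^k\cap\mathcal Q}\ \sup_{|\Omega-j|_\infty\le1}|\widehat{\mathbf 1_\Delta}(\Omega)|\lesssim(\log N)^C.$$

*Proof.* Write $\mathbf 1_\Delta=\chi_0\prod_i\mathbf 1_{[0,1]}(a_i(t))$, where $\chi_0\in C_c^\infty$ and the $a_i$ are the defining affine functions. Mollify $\mathbf 1_{[0,1]}$ at scale $N^{-3}$. This changes $\widehat{\mathbf 1_\Delta}$ by $O(N^{-3})$. The mollified indicator has a Fourier transform of $L^1$ norm $O(\log N)$. So, up to that error, $\widehat{\mathbf 1_\Delta}$ is the convolution of the Schwartz function $\widehat\chi_0$ with a measure of mass $O((\log N)^C)$. $\square$

### Function spaces

We place time on the circle $\mathbb R/2\pi\mathbb Z$ and set
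$$\|w\|_{X^{\sigma,b}}^2=\sum_{\lambda\in\mathbb Z,\ n\in\mathbb Z^d}\omega_n^{2\sigma}\langle|\lambda|-\omega_n\rangle^{2b}|\widehat w(\lambda,n)|^2.$$
Write $X_-=X^{0,1/2-2\delta}$ and $X_+=X^{0,1/2+\delta}\subset C_tL_x^2$.

Fix $\tau\in(0,1]$ and $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[0,1]$. In Sections 2–5, $If$ stands for $\chi\,I(\mathbf 1_{[0,\tau]}f)$. This changes nothing on $[0,\tau]$. The standard Duhamel and time-localization estimates [14, §2.6], applied to each half-wave, give
$$\|P_MIf\|_{X_+}\lesssim\tau^\delta M^{-1}\|f\|_{X_-^*},\qquad X_-^*=X^{0,-1/2+2\delta}. \tag{5}$$
All constants are independent of $\tau$.

Our operators will also act on Malliavin derivatives. For a Hilbert–Schmidt map $Y:\mathcal H\to X_\pm$, put
$$\|Y\|_{K,\pm}=\|Y\|_{\rm op}+K^{-d/2}\|Y\|_{\rm HS}.$$
For $\mathcal T=P_M\mathcal TP_Q$, let $\|\mathcal T\|_*$ be the least constant such that
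$$\|\mathcal TY\|_{\min(K,M),+}\le\tau^\delta\|\mathcal T\|_*\|Y\|_{K,-}\quad\text{for all $Y$ and all }K\le Q. \tag{6}$$
This norm is submultiplicative, because $\|Y\|_{K,\pm}$ decreases in $K$. Taking $Y$ of rank one and $K=1$ shows that $\|\mathcal T\|_{X_-\to X_+}\le\tau^\delta\|\mathcal T\|_*$.

For $\nu=(\pm,\nu_0)$ with $\nu_0\in\mathbb Z$, define $e_\nu:L^2_x\to L^2_{t,x}$ by the multiplier $e^{it(\pm\lfloor\omega_n\rfloor+\nu_0)}$.

**Lemma 4.** *Let $W=P_MWP_Q$ be a random operator on $L^2_{t,x}$, and let $N\ge M,Q$. Suppose that $[W]_{\rm op}\lesssim N^C$ and*
$$\sup_{\nu,\nu'}\,[e_{\nu'}^*We_\nu]_{\rm op}\le a,\qquad a\ge N^{-C}.$$
*Then $[IW]_*\lesssim N^{C'\delta}M^{-1}a$, with $C'$ independent of $\delta$.*

*Proof.* Let $\pi$ project onto $\big||\lambda|-\omega_n\big|\le N^{C_1}$. The operator $W-\pi W\pi:X_-\to X_-^*$ has norm $\lesssim N^{-C_1/4}\|W\|_{\rm op}$. For $C_1$ large, its contribution is acceptable even after a loss of $N^{d/2}$.

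Splitting by the sign of $\lambda$, write $w=\sum_\nu e_\nu w_\nu$ with $\sum_\nu\langle\nu_0\rangle^{1-4\delta}\|w_\nu\|^2\sim\|w\|_{X_-}^2$. Put
$$\alpha^2=\sum_{|\nu_0|,|\nu_0'|\lesssim N^{C_1}}(\langle\nu_0\rangle\langle\nu_0'\rangle)^{-1+4\delta}\|e_{\nu'}^*We_\nu\|^2_{\rm op}.$$
Then $[\alpha]\lesssim N^{C'\delta}a$. By Cauchy–Schwarz, $\|\pi W\pi\|_{X_-\to X_-^*}\lesssim\alpha$.

Each map $e_{\nu'}^*W\pi Y$ has rank $O(M^d)$. The same computation therefore gives $\|\pi W\pi Y\|_{\rm HS}\lesssim M^{d/2}\alpha\|Y\|_{\rm op}$. These two bounds and (5) give (6). $\square$

We call $a$ a *kernel bound* for $W$. The two crude polynomial hypotheses are evident in all our applications.

For example, let $G$ be stationary. Bernstein's inequality and hypercontractivity give
$$[P_NG]_{L^1_tL^\infty_x}\lesssim N^{d/p}[P_NG]_{L^p_{t,x}}\lesssim_pN^{d/p}[P_NG]_{X_+}.$$
Lemma 4, applied after normalizing $P_NG$, yields
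$$[\,w\mapsto P_MI(P_NG\cdot P_Qw)\,]_*\lessapprox M^{-1}[P_NG]_{X_+}. \tag{7}$$

## 3. The linearized operator

For an operator $\mathcal T$, write
$$\mathcal T_{MQ}=P_M\mathcal TP_Q,\qquad \mathcal T^\uparrow=\sum_{M>Q}\mathcal T_{MQ},\qquad \mathcal T^\downarrow=\sum_{M\le Q}\mathcal T_{MQ}.$$
With $V=I(\Psi^2-\mathbb E\Psi^2)$, define
$$T_1w=2I(\Psi w),\qquad T_2w=2I(Vw),$$
$$A=T_1^\uparrow,\qquad B=T_1^\downarrow,\qquad Z_0=BA+T_2.$$
The letters $Z,Z'$ stand for any of $BA$, $T_2$, $Z_0$.

**Proposition 5.** *Let $R=\max(M,Q)$ and $\mu=\min(M,Q)$. Then:*

(a) $[(T_1)_{MQ}]_*\lessapprox M^{-1}R^r\mu^{-1/2}$;

(b) $[(BA)_{MQ}]_*\lessapprox M^{-1}R^{2r-3/2}\mu^{-1/2}$;

(c) $[(T_2)_{MQ}]_*\lessapprox M^{-1}(1+R^{2r-3/2}\mu^{-1/2})$;

(d) $[\mathcal T_{MQ}]_*\lessapprox M^{-1}$ *for* $\mathcal T\in\{BZ^\uparrow,\ Z^\downarrow A,\ Z^\downarrow Z'^\uparrow\}$.

*Proof.* **Reduction to counting.** Remove the outer $I$ and fix the dyadic size of every frequency. Each operator $W$ that we estimate directly is described by a tree with at most three trivalent vertices, one for each multiplication. The external edges carry the input frequency $q$, the output frequency $m$, and the frequencies $\ell_i$ of the factors $\Psi$. Each internal edge carries a factor $I$ and a frequency $k_i$.

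Expand all sines into exponentials. By (3), the kernel of $e_{\nu'}^*We_\nu$ is a sum of boundedly many terms, each bounded by a constant times
$$\prod_i|\phi(\ell_i)|\prod_i\omega_{k_i}^{-1}\cdot|\widehat{\mathbf 1_\Delta}(\Omega+\Omega^0)|.$$
Here $\Omega_v=\pm\omega\pm\omega\pm\omega+O(1)$ involves the three frequencies at the vertex $v$. The set $\Delta$ is as in Lemma 3, and $\Delta$ and $\Omega^0$ do not depend on the frequencies. We call the product of the first two factors the *amplitude*.

By Lemma 3, at logarithmic cost we may replace the last factor by the constraints $|\Omega_v-j_v|\lesssim1$, with each $j_v$ fixed. This is uniform in the variables $\varsigma_i$, which range over a space of finite measure. It also applies after a Wick contraction, which sets $\ell_i=-\ell_{i'}$ and $\varsigma_i=\varsigma_{i'}$.

Once one edge at a vertex is known, Lemma 2 counts the choices for another edge there. By Schur's test, the squared norm of a flattening is at most the squared amplitude times two counts: the number of configurations given its input side, and the number given its output side. Lemmas 1 and 4 then give the operator estimate.

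**(a)** Let $\ell$ have size $L\lesssim R$. Given $q$ or $m$, there are $\lesssim L^d/\min(L,\mu)$ choices of $\ell$. The kernel bound is
$$L^r\min(L,\mu)^{-1/2}\lesssim R^r\mu^{-1/2}.$$

**(b)** We have $(BA)_{MQ}=\sum_N(T_1)_{MN}(T_1)_{NQ}$, summed over $N\ge M$, $N>Q$. For $N<64R$, use (a) twice. For $N\ge64R$, split the product into its second chaos and its mean.

*The second chaos.* The vertices are $(q,\ell_1,k)$ and $(k,\ell_2,m)$, and the amplitude is $\lesssim N^{2r-d-1}$. The four flattenings have the following counts.

| Flattening | Given the input side | Given the output side |
|---|---|---|
| $q\to(m,\ell_1,\ell_2)$ | $N^dQ^{-1}M^{d-1}$ | $1$ |
| $(q,\ell_1,\ell_2)\to m$ | $1$ | $N^dM^{-1}Q^{d-1}$ |
| $(q,\ell_1)\to(m,\ell_2)$ | $M^{d-1}$ | $Q^{d-1}$ |
| $(q,\ell_2)\to(m,\ell_1)$ | $M^{d-1}$ | $Q^{d-1}$ |

In the first row we choose $\ell_1$ and then $m$; the second row is symmetric. In the last two rows, the given side determines an edge of size $\sim N$ at the vertex of the unknown frequency $m$ or $q$.

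The kernel bound is therefore $N^{2r-1}(R/N)^{d/2}(MQ)^{-1/2}$. Its sum over $N$ is $\lesssim R^{2r-3/2}\mu^{-1/2}$.

*The mean.* It vanishes unless $M=Q$. Summed over $N\ge64Q$, it acts on the mode $q$ by a constant multiple of the Volterra kernel
$$\sum_{\omega_k\ge64Q}\frac{\phi(k-q)^2}{\omega_k}\sin((t-t')\omega_k)\,C_{k-q}(t,t').$$
Split this sum into the regions $N\le\max(\omega_k,\omega_{k-q})<2N$. In case (F), the last term of (4) contributes $O(N^{2r-2})$, and the factor $t'=\int_0^1\mathbf 1_{t'\ge a}\,da$ is covered by Lemma 3. It remains to treat
$$\sum_k\frac{\phi(k-q)^2}{\omega_k}\sin\big((t-t')(\omega_k\pm\omega_{k-q})\big).$$

For the plus sign, the weight is $O(N^{2r-d-1})$ and the count is $O(N^{d-1})$.

For the minus sign, the count is $O(N^d/Q)$. If $N\ge128Q$, the involution $k\mapsto q-k$ preserves the region and reverses the sign of the sine. We may then replace the weight by
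$$\frac12\Big(\frac{\phi(k-q)^2}{\omega_k}-\frac{\phi(k)^2}{\omega_{k-q}}\Big)=O(QN^{2r-d-2}),$$
where we used (2). If $N=64Q$, the original weight already obeys this bound.

In every case the kernel bound is $N^{2r-2}$. Since $r<1$, its sum is $\lesssim Q^{2r-2}$, as required.

**(c)** This is a pure second chaos with vertices $(q,m,k)$ and $(k,\ell_1,\ell_2)$. Let $k,\ell_1,\ell_2$ have sizes $K,L_1,L_2$, with $L_1\le L_2$. Then $K\lesssim\min(R,L_2)$.

In each flattening, the two counts together involve one choice of $k$ at the first vertex and one choice of $\ell_1$ at the second. Indeed, if $\ell_1,\ell_2$ lie on the same side, both choices are made given the other side. If they lie on opposite sides, choose $\ell_1$ given the side of $\ell_2$, and choose $k$ given the side of $\ell_1$. The squared kernel bound is thus
$$K^{-2}(L_1L_2)^{2r-d}\frac{K^d}{\min(K,\mu)}\frac{L_1^d}{\min(K,L_1)}\lesssim\frac{K^{4r-3}}{\min(K,\mu)}\Big(\frac K{L_2}\Big)^{d-4r}.$$
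Since $4r<d$, we can sum over $L_2$. Finally, $K^{4r-3}/\min(K,\mu)\lesssim1+R^{4r-3}/\mu$.

**(d)** Let $N\ge R$ be the frequency between the two factors. For $Z^\downarrow Z'^\uparrow$, parts (b) and (c) give $M^{-1}(N^{-1}+N^{4r-4})$, which is summable. For the other two operators, (a)–(c) give
$$M^{-1}\big(N^{r-1}+N^{3r-3}(N/MQ)^{1/2}\big).$$
This is summable over $N\le64MQ$.

Now let $N>64MQ$. Up to exchanging $q$ and $m$, there are two trees.

* *The chain* has vertices $(q,\ell_1,k_1)$, $(k_1,\ell_2,k_2)$, $(k_2,\ell_3,m)$. Here $k_2$ has size $N$, $k_1$ has size $K\ge N$, and $\ell_2$ has size $L\lesssim K$.
* *The branch* has vertices $(q,\ell_1,k_1)$, $(k_1,m,k_2)$, $(k_2,\ell_2,\ell_3)$. Here $k_1,k_2,\ell_1$ have size $\sim N$. The frequencies $\ell_2,\ell_3$ have sizes $L\le K$, with $K\gtrsim N$.

For the third chaos, bound every flattening by the Hilbert–Schmidt norm. Choose $k_2$, $m$, $\ell_2$, $q$ in this order. In both trees the total count is
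$$\lesssim N^d(MQ)^{d-1}L^d/\min(L,N).$$
The squared amplitude is $\lesssim(KN)^{2r-d-2}L^{2r-d}$ for the chain and $\lesssim N^{2r-d-4}(KL)^{2r-d}$ for the branch. In both cases the squared kernel bound is
$$\lesssim(MQ/N)^{d-1}N^{6r-6}(N/K)^{d-4r}.$$

For the first chaos, pairings of adjacent Gaussians in the chain are impossible, since they force $k_2=q$ or $k_1=m$. In the branch, the pairing of $\ell_2$ with $\ell_3$ was subtracted in the definition of $V$. Each remaining pairing leaves one Gaussian at frequency $m-q$ and a loop whose frequencies have size $\sim N$.

Given $m,q$, count the loop frequency at the vertex of the larger of the two. There are $\lesssim N^d/R$ choices, so the coefficient of the remaining Gaussian is $\lessapprox\omega_{m-q}^{r-d/2}N^{2r-2}/R$. Both flattenings are then $\lessapprox R^{r-1}N^{2r-2}$.

These kernel bounds sum over $L,K,N$ to $\lessapprox1$. $\square$

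Set
$$\mathcal A=A+Z_0^\uparrow,\qquad\mathcal B=B+Z_0^\downarrow,\qquad\mathcal R=BZ_0^\uparrow+Z_0^\downarrow A+Z_0^\downarrow Z_0^\uparrow.$$
Expanding the product gives the factorization
$$1-T_1-T_2=(1-\mathcal B)(1-\mathcal A)-\mathcal R. \tag{8}$$

## 4. The stochastic sources

Say that a random field $G$ has *regularity* $\sigma$ if $[P_NG]_{X_+}\lessapprox\tau^\delta N^{-\sigma}$.

### A calculus for Malliavin derivatives

Let $\mathcal C(\alpha,\sigma)$ be the class of random operators $Y:\mathcal H\to X_-$ admitting a decomposition
$$Y=\sum_{K\le N}Y_{N,K},\qquad P_NY_{N,K}=Y_{N,K},\qquad[Y_{N,K}]_{K,-}\lessapprox K^{-\sigma-d/2}(K/N)^\alpha. \tag{9}$$
These classes decrease in both parameters. Say that $\mathcal T$ has *type* $(\alpha_0,\alpha_1,g)$ if
$$[\mathcal T_{MN}]_*\lessapprox\begin{cases}M^{-g}(N/M)^{\alpha_0},&M\le N,\\ N^{-g}(N/M)^{\alpha_1},&M\ge N.\end{cases}$$

**Lemma 6.** *Suppose that $\alpha_0<\min(\alpha,\sigma+d/2)$ and $\alpha_1\le\alpha+g$. Then an operator of type $(\alpha_0,\alpha_1,g)$ maps $\mathcal C(\alpha,\sigma)$ into $\mathcal C(\alpha_1,\sigma+g)$. The image satisfies (9) with $\tau^{-\delta}[\,\cdot\,]_{K,+}$ in place of $[\,\cdot\,]_{K,-}$.*

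*Proof.* Assign $\mathcal T_{MN}Y_{N,K}$ to the index $(M,\min(K,M))$ and use (6).

If $K\le N\le M$, the bound is
$$K^{-\sigma-g-d/2}(K/M)^{\alpha_1}(K/N)^{\alpha+g-\alpha_1},$$
and the sum over $N$ costs at most a logarithm.

If $K\le M\le N$, summing over $N$ gives $K^{-\sigma-g-d/2}(K/M)^{\alpha+g}$.

If $M\le K\le N$, summing over $N$ gives $M^{-g}(K/M)^{\alpha_0}K^{-\sigma-d/2}$. Summing this over $K$ gives $M^{-\sigma-g-d/2}$. $\square$

Let $\Theta=D\Psi$. The functions $\mathbf 1_{[a,1]}(t)e^{\pm it\omega_n+in\cdot x}$ are uniformly bounded in $X_-$. So (3) gives $\Theta\in\mathcal C(1,-r)$, using only terms with $K=N$.

Every derivative to which we apply the Poincaré inequality will be a sum of images under Lemma 6. Summing (9) over $K$, we obtain for these derivatives:
$$DG\in\mathcal C(\alpha,\sigma)\ \Longrightarrow\ G-\mathbb EG\text{ has regularity }\min(\alpha,\sigma). \tag{10}$$

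Proposition 5 gives the types in the following table. For $\sigma\ge-r$, Lemma 6 applies because $r<\min(1,d/2-r)$.

| Operator | Type | Action |
|---|---|---|
| $A$ | $(0,\kappa,\frac32-r)$ | $\mathcal C(\kappa,\sigma)\to\mathcal C(\kappa,\sigma+\frac32-r)$ |
| $B$ | $(r,1,\frac32-r)$ | $\mathcal C(1,\sigma)\to\mathcal C(1,\sigma+\frac32-r)$ |
| $Z^\uparrow$ | $(0,\frac12,1)$ | $\mathcal C(\kappa,\sigma)\to\mathcal C(\kappa,\sigma+1)$ |
| $Z^\downarrow$ | $(\frac12,1,1)$ | $\mathcal C(1,\sigma)\to\mathcal C(1,\sigma+1)$ |
| those in (d) | $(0,1,1)$ | $\mathcal C(\kappa,\sigma)\to\mathcal C(1,\sigma+1)$ |

In particular $DV=T_1\Theta\in\mathcal C(\kappa,\frac32-2r)$, so $V$ has regularity $\frac32-2r$.

### The general case

Define the stationary fields
$$S=T_1V+I(V^2),\qquad G_0=S-\mathbb ES,\qquad G_{k+1}=\mathcal BG_k-\mathbb E\mathcal BG_k,$$
and put $k_0=1+\lceil1/\kappa\rceil$.

**Proposition 7.** *The fields $G_0,\dots,G_{k_0}$ have regularity $\kappa$, and $G_{k_0}$ has regularity $1$.*

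*Proof.* **Step 1: the derivative of $S$.** We have
$$DS=T_2\Theta+T_1^2\Theta+T_2T_1\Theta=AT_1\Theta+Z_0\Theta+B^2\Theta+T_2T_1\Theta.$$
Call an operator *good* if it is a finite sum of elements of $\mathcal C(1,\kappa)$ and of terms $Z^\uparrow Y$ with $Y\in\mathcal C(\kappa,-r)$. By the table, good operators lie in $\mathcal C(\kappa,\kappa)$, and $\mathcal B$ maps them into $\mathcal C(1,\kappa)$.

The operators $Z\Theta$, $B^2\Theta$ and
$$ZT_1\Theta=Z^\uparrow T_1\Theta+(Z^\downarrow A)\Theta+Z^\downarrow B\Theta$$
are good. The remaining term $AT_1\Theta$ lies in $\mathcal C(\kappa,\kappa)$, and
$$\mathcal BAT_1\Theta=(BA)T_1\Theta+(Z_0^\downarrow A)T_1\Theta$$
is good. Hence
$$DS,\ \mathcal BDS\in\mathcal C(\kappa,\kappa),\qquad\mathcal B^2DS\in\mathcal C(1,\kappa). \tag{11}$$

**Step 2: the derivative of $\mathcal B$.** Let $G$ be stationary with regularity $\sigma\in[\kappa,1]$. We claim that
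$$(D\mathcal B)G\in\mathcal C(1,\sigma+\kappa). \tag{12}$$
Differentiating $B$, $T_2^\downarrow$ and $(BA)^\downarrow$ in turn gives $(D\mathcal B)G=\mathcal M\Theta+\mathcal MT_1\Theta+\mathcal M'\Theta$, where
$$\mathcal Mf=2\sum_{M\le Q}P_MI(fP_QG),$$
$$\mathcal M'f=2\sum_{M\le Q<N}P_M\big(T_1P_NI(fP_QG)+I(fP_NT_1P_QG)\big).$$

Restrict $f$ to any dyadic shell. By (7) and Proposition 5(a), the summands of $\mathcal M$ are $\lessapprox M^{-1}Q^{-\sigma}$ in $[\,\cdot\,]_*$. Those of $\mathcal M'$ are $\lessapprox M^{-3/2}N^{-\kappa}Q^{-\sigma}$.

Thus all blocks of $\mathcal M$ and $\mathcal M'$ with output size $M$ are $\lessapprox M^{-1-\sigma}$, and both operators have type $(0,1,1+\sigma)$. Since $\Theta,T_1\Theta\in\mathcal C(\kappa,-r)$, Lemma 6 proves (12).

**Step 3: induction.** We have $DG_{k+1}=\mathcal BDG_k+(D\mathcal B)G_k$. By (10)–(12), $G_0$ and $G_1$ have regularity $\kappa$, and $DG_2\in\mathcal C(1,\kappa)$.

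Suppose $DG_k\in\mathcal C(1,\sigma)$ with $\kappa\le\sigma\le1$. Then $G_k$ has regularity $\sigma$, and the table and (12) give $DG_{k+1}\in\mathcal C(1,\sigma+\kappa)$. Hence $DG_{k_0}\in\mathcal C(1,1)$. $\square$

Put $G=\sum_{k<k_0}G_k$. With $w=w_1+w_2$, consider the system
$$w_1=G+\mathcal Aw,\qquad w_2=G_{k_0}+\mathcal Bw_2+\mathcal Rw+I(w^2). \tag{13}$$
By stationarity,
$$\mathbb ES+\sum_{k<k_0}\mathbb E\mathcal BG_k=I(c')$$
for a continuous deterministic function $c'(t)$. By causality, $c'$ does not depend on $\tau$.

Since $(1-\mathcal B)G+G_{k_0}=S-I(c')$, identity (8) turns (13) into
$$(1-T_1-T_2)w=S-I(c')+I(w^2).$$
Therefore $u=\Psi+V+w$ solves (1) on $[0,\tau]$ with $c=\mathbb E\Psi^2+c'$.

### The case $r<3/4$

Here we use the simpler system
$$w_1=V+Aw,\qquad w_2=BV+Bw_2+BAw+I(w^2). \tag{14}$$
It implies $w=V+T_1w+I(w^2)$. So $u=\Psi+w$ solves (1) with $c=\mathbb E\Psi^2$.

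The field $V$ has positive regularity $\frac32-2r$. We show that $BV$ has regularity $\min(1,3-3r)$, which exceeds $r$.

The field $BV$ is odd in $\xi$, hence centered, and
$$D(BV)=BA\Theta+B^2\Theta+(DB)V.$$
By Proposition 5(b), $BA$ now has type $(0,1,3-2r)$. So the first two terms lie in $\mathcal C(1,3-3r)$.

The Hilbert–Schmidt norm of the last term involves only the flattening $q\to(m,\ell)$ from the proof of Proposition 5(a). For $M\le Q$, its norm is $\lessapprox Q^{r-d/2}M^{(d-1)/2}$. Indeed, for $M\ll Q$ we count $m$ given $q$, and for $M\sim Q$ this is the bound already proved.

Apply the operator-norm part of Lemma 4, with values in $L^2\otimes\mathcal H$. We obtain
$$[P_M(DB)V]_{\rm HS}\lessapprox\tau^\delta\sum_{Q\ge M}M^{-3/2}Q^r(M/Q)^{d/2}Q^{2r-3/2}\lessapprox\tau^\delta M^{3r-3}.$$
The Poincaré inequality proves the claim.

## 5. Summing the Picard series: proof of Theorem 1

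Use (14) if $r<3/4$ and (13) otherwise. For $U=(w_1,w_2)$, write the system as
$$U=F+\mathcal LU+\mathcal N(U,U),\qquad\mathcal N(U,U')=(0,I(ww')). \tag{15}$$

Choose $\sigma_1\in(0,\kappa)$ below the regularity of the first component of $F$. Choose $\sigma_2\in(r,1)$ below the regularity of the second. Now fix $\delta$ small, put $\gamma=\delta/2$, and let
$$\mathcal X=X^{\sigma_1,1/2+\gamma}\times X^{\sigma_2,1/2+\gamma},\qquad\mathcal X'=X^{\sigma_1+\gamma,1/2+\delta}\times X^{\sigma_2+\gamma,1/2+\delta}.$$

By Proposition 5, the blocks of the three operators in $\mathcal L$ are bounded, in the sense of $\lessapprox$, by
$$M^{-\kappa}\mathbf 1_{M>Q},\qquad M^{-1/2}(Q/M)^r\mathbf 1_{M\le Q},\qquad M^{-1}.$$
Summing the blocks, and using Section 4 for $F$, gives
$$[F]_{\mathcal X'}+[\mathcal L]_{\mathcal X\to\mathcal X'}\lesssim\tau^\delta. \tag{16}$$

We do not have a deterministic bound for $\mathcal N$ on $\mathcal X$. However, let $U,U'$ be covariant polynomials, where the two components of a pair share the same $n$. Hypercontractivity gives
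$$\mathbb E|ww'(t,x)|^2\lesssim\mathbb E\|w(t)\|_{L^2}^2\,\mathbb E\|w'(t)\|_{L^2}^2.$$
By (5), with a constant depending on the degrees,
$$[\mathcal N(U,U')]_{\mathcal X'}\lesssim\tau^\delta[U]_{\mathcal X}[U']_{\mathcal X}. \tag{17}$$

Let $\Pi_M$ project onto the space-time frequencies $M\le\langle(\lambda,n)\rangle<2M$. Its range has an orthonormal basis of $O(M^{d+1})$ plane waves. Since $\langle(\lambda,n)\rangle\lesssim\omega_n\langle|\lambda|-\omega_n\rangle$,
$$\|\Pi_M\|_{\mathcal X'\to\mathcal X}\lesssim M^{-\gamma}. \tag{18}$$

### Trees and pieces

A *tree* $\mathfrak t$ is a finite ordered rooted tree in which each vertex $v$ has at most two children and carries a dyadic label $M_v$. Its value in $\mathcal X$ is defined recursively. At a vertex with zero, one or two children we use, respectively,
$$\Pi_{M_v}F,\qquad\Pi_{M_v}\mathcal L(\cdot),\qquad\Pi_{M_v}\mathcal N(\cdot,\cdot).$$

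Fix an integer $J\ge4(d+2)/\gamma$. A *piece* $\mathfrak p$ is such a tree with at most $J$ generations of vertices, in which some arguments may be left open. Each open argument $i$ is restricted to the range of some $\Pi_{M_i}$. Thus a piece is a multilinear map with fewer than $2^J$ vertices.

Insert plane waves into the open arguments. Every intermediate value is then a covariant polynomial of degree bounded in terms of $J$ and $k_0$. Apply (16)–(18) at each vertex and sum over the basis vectors. This gives
$$[\mathfrak p]_{\rm op}\lesssim\tau^\delta\prod_vM_v^{-\gamma}\prod_iM_i^{d+1}. \tag{19}$$

### Dependence on the cutoff

The symbols
$$\phi_\Lambda+\theta\Lambda^{r+s}(\phi_{2\Lambda}-\phi_\Lambda),\qquad|\theta|\le1,$$
satisfy (2) uniformly. The corresponding piece is a polynomial in $\theta$ of bounded degree, so its coefficients also obey (19).

Taking $\theta=\Lambda^{-(r+s)}$ shows that $\mathfrak p_{2\Lambda}-\mathfrak p_\Lambda$ obeys (19) with the extra factor $\Lambda^{-(r+s)}$. Since $r+s>0$, every piece converges almost surely, and (19) holds for $\sup_\Lambda\|\mathfrak p_\Lambda\|_{\rm op}$. The same argument compares two choices of $\rho$ and shows that the limits agree.

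Define
$$\Xi_\tau=\sum_{\mathfrak p}\sup_\Lambda\|\mathfrak p_\Lambda\|_{\rm op}\prod_vM_v^{\gamma/2}\prod_iM_i^{-d-2}.$$
There are finitely many shapes of pieces, so $\mathbb E\Xi_\tau\lesssim\tau^\delta$. For any fixed $\eta\in(0,1)$, there is therefore almost surely some $\tau\in2^{-\mathbb N}$ with $\Xi_\tau\le\eta$. Take the largest such $\tau$.

### Cutting a tree

Let $\mathfrak t$ have $n$ vertices. By the pigeonhole principle there is a residue $j$ modulo $J$ such that
$$\prod_{\operatorname{depth}(v)\equiv j}M_v\le\Big(\prod_vM_v\Big)^{1/J}.$$
Cut the edge joining each non-root vertex of this class to its parent. This expresses $\mathfrak t$ as a composition of at least $n2^{-J}$ pieces. The labels of the open arguments are the labels of the vertices at which we cut. Hence, uniformly in $\Lambda$,
$$\|\mathfrak t_\Lambda\|_{\mathcal X}\le\eta^{n2^{-J}}\prod_vM_v^{-\gamma/2+(d+2)/J}\le\eta^{n2^{-J}}\prod_vM_v^{-\gamma/4}.$$

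There are at most $3^n$ shapes, and the sum over labels costs $C_\gamma^n$. Choosing $\eta$ small, we obtain
$$\sum_{\mathfrak t\text{ with }n\text{ vertices}}\ \sup_\Lambda\|\mathfrak t_\Lambda\|_{\mathcal X}\le2^{-n}. \tag{20}$$

### Conclusion

Set $U_\Lambda=\sum_{\mathfrak t}\mathfrak t_\Lambda$. A tree with $n$ vertices has spatial frequencies $O(n\Lambda)$. By (20), for fixed $\Lambda$ the series converges absolutely together with all its spatial derivatives.

Sorting the trees by their roots now shows that $U_\Lambda$ solves (15). By Section 4 it yields a spatially smooth solution of (1) on $[0,\tau]$. Such solutions are unique, so this is $u_\Lambda$.

Every tree converges as $\Lambda\to\infty$, because its pieces do. By (20) and dominated convergence, $U_\Lambda$ converges in $\mathcal X\subset(C_tL^2_x)^2$, to a limit independent of $\rho$.

Finally, $\Psi_\Lambda=\rho(\nabla/\Lambda)\Psi$ converges in $C_tH^{s'}$. When (13) is used we also need $V_\Lambda$. It has regularity $\frac32-2r>-\frac12>s$, and it converges by the same polynomial argument as the pieces. This proves Theorem 1. $\square$

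## 6. The obstruction at $s=-1$: proof of Theorem 2

Since $s\le-1$,
$$\Gamma_\Lambda:=\sum_\ell\phi_\Lambda(\ell)^2\omega_\ell^{-2}\to\infty.$$

Suppose that the family in Theorem 2 is tight, and apply $\partial_t^2+1-\Delta$. Then the pairing of
$$\Phi_\Lambda=\Psi_\Lambda V_\Lambda-m_\Lambda\Psi_\Lambda-c_\Lambda$$
with any test function is tight. By hypercontractivity and the Paley–Zygmund inequality, it is bounded in $L^2(\Omega)$. Thus $\mathbb E D_h\Phi_\Lambda=\mathbb E(\Phi_\Lambda\xi(h))$ is bounded in $\mathcal D'$ for every $h\in\mathcal H$. By linearity we may take $h$ complex.

Fix $n$ and let $f(t)=D_h\widehat\Psi_\Lambda(t,n)$, which is independent of $\Lambda$ for $\Lambda$ large. Computing $\mathbb ED_h\Phi_\Lambda$ shows that
$$2\int_0^t\mathcal K_n(t,t')f(t')\,dt'-m_\Lambda(t)f(t)\quad\text{is bounded in }\mathcal D'(0,\tau), \tag{21}$$
where
$$\mathcal K_n(t,t')=\sum_\ell\phi_\Lambda(\ell)^2\,\frac{\sin((t-t')\omega_{n+\ell})}{\omega_{n+\ell}}\,C_\ell(t,t').$$

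**Case (F).** Take $n=0$. Every $f\in C_c^\infty(0,\tau)$ occurs, by taking $h=f''+f$. Choose nonzero $f,\psi\ge0$ in $C_c^\infty(0,\tau)$, with the support of $f$ to the left of that of $\psi$. Testing (21) against $\psi$ removes $m_\Lambda$.

By (4), $\omega_\ell^{-1}\sin((t-t')\omega_\ell)C_\ell(t,t')$ equals $1/(8\omega_\ell^2)$ plus terms with phases $2(t-t')\omega_\ell$, $2t\omega_\ell$ or $2t'\omega_\ell$. These terms decay rapidly in $\ell$ after testing. The pairing is therefore
$$\tfrac14\Gamma_\Lambda\int f\int\psi+O(1),$$
which contradicts (21).

**Case (D).** Now $\mathcal K_n$ is a function of $t-t'$. Take $n=(1,0,\dots,0)$ and $f=e^{i\sqrt2t}$. Multiply (21) by $e^{-i\sqrt2t}$ and take the imaginary part, which removes $m_\Lambda$. Differentiating in $t$ shows that $\mathcal K_n(t)\sin(\sqrt2t)$ is bounded in $\mathcal D'(0,\tau)$. The sine is positive on $(0,\tau)$, so $\mathcal K_n$ is bounded there too.

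Take a nonzero $\psi\ge0$ in $C_c^\infty(0,\tau)$ and set
$$H(y)=\int\psi(t)\sin(ty)\,dt.$$
This is an odd Schwartz function with $yH(y)>0$ for $0<|y|\le1$. The terms with phase $\omega_{n+\ell}+\omega_\ell$ contribute $O(1)$, so
$$\int\mathcal K_n\psi=\frac12\sum_\ell\phi_\Lambda(\ell)^2\,\frac{H(\omega_{n+\ell}-\omega_\ell)}{\omega_{n+\ell}}+O(1).$$

With $y=n\cdot\ell/\omega_\ell$ we have
$$\omega_{n+\ell}=\omega_\ell+y+\frac{1-y^2}{2\omega_\ell}+O(\omega_\ell^{-2}).$$
Hence
$$\frac{H(\omega_{n+\ell}-\omega_\ell)}{\omega_{n+\ell}}=\frac{H(y)}{\omega_\ell}+\frac{\frac12(1-y^2)H'(y)-yH(y)}{\omega_\ell^2}+O(\omega_\ell^{-3}).$$

The first term cancels under $\ell\mapsto-\ell$. In the second, replace the sum by an integral, and replace $y$ by $n\cdot\ell/|\ell|$. All errors are
$$O\Big(\sum_{|\ell|\lesssim\Lambda}\omega_\ell^{-2s-d-3}\Big)=o(\Gamma_\Lambda).$$

Since $\phi_\Lambda$ is radial, $y$ is then distributed according to the probability measure $d\varpi=c_d(1-y^2)^{(d-3)/2}dy$ on $[-1,1]$. Integration by parts gives
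$$\int(1-y^2)H'\,d\varpi=(d-1)\int yH\,d\varpi.$$
Therefore
$$\int\mathcal K_n\psi=\Gamma_\Lambda\Big(\frac{d-3}4\int yH(y)\,d\varpi+o(1)\Big).$$
Since $d\ge4$, this tends to infinity, a contradiction. $\square$

## References

1. B. Baker, *Approximation algorithms for NP-complete problems on planar graphs*, J. ACM 41 (1994).
2. B. Bringmann, *Invariant Gibbs measures for the three-dimensional wave equation with a Hartree nonlinearity II: dynamics*, J. Eur. Math. Soc. 26 (2024).
3. Y. Deng, A. Nahmod, H. Yue, *Random tensors, propagation of randomness, and nonlinear dispersive equations*, Invent. Math. 228 (2022).
4. Y. Deng, A. Nahmod, H. Yue, *The probabilistic scaling paradigm*, arXiv:2308.08411.
5. A. Deya, *A non-linear wave equation with fractional perturbation*, arXiv:1707.02761.
6. A. Deya, *On a non-linear 2D fractional wave equation*, arXiv:1710.08257.
7. M. Gubinelli, H. Koch, T. Oh, *Paracontrolled approach to the three-dimensional stochastic nonlinear wave equation with quadratic nonlinearity*, J. Eur. Math. Soc. 26 (2024).
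8. G. Li, J. Li, S. Liu, T. Oh, N. Tzvetkov, *Probabilistic well-posedness of dispersive PDEs beyond variance blowup II: quadratic nonlinear wave equation*, arXiv:2611.30936.
9. P. Linares, F. Otto, M. Tempelmayr, P. Tsatsoulis, *A diagram-free approach to the stochastic estimates in regularity structures*, Invent. Math. 237 (2024).
10. D. Nualart, *The Malliavin Calculus and Related Topics*, 2nd ed., Springer, 2006.
11. T. Oh, M. Okamoto, *Comparing the stochastic nonlinear wave and heat equations: a case study*, arXiv:1908.03490.
12. T. Oh, N. Tzvetkov, *On probabilistic ill-posedness*, arXiv:2607.07628.
13. V. de la Peña, E. Giné, *Decoupling: From Dependence to Independence*, Springer, 1999.
14. T. Tao, *Nonlinear Dispersive Equations: Local and Global Analysis*, CBMS 106, AMS, 2006.
15. G. Zhao, *A singular stochastic wave–Klein–Gordon system with rough Gaussian forcing and distinct propagation speeds*, arXiv:2607.10813.
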